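\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qpb}{\overline{\mathbf{Q}}_p}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Intersection of orbits of automorphisms in any dimension}
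\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f,g$ be loxodromic automorphisms of an irreducible quasiprojective variety of any dimension, in characteristic
zero. We prove that if a Zariski dense orbit of $f$ has infinitely many points in common with an orbit of $g$, then $f$
and $g$ have a common iterate. For affine surfaces this is a theorem of Abboud. More generally, we describe the set of
pairs $(n,m)$ with $f^n(x)=g^m(y)$ for arbitrary finite \'etale endomorphisms, with no assumption on dynamical degrees
or on density. The proof transports the $p$-adic arc that interpolates the orbits to the complex numbers and applies
the uniformisation theorem to its analytic continuation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Loxodromic automorphisms}
Unless otherwise stated, $K$ is an algebraically closed field of characteristic zero, and varieties are reduced and
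quasiprojective. Let $X$ be an irreducible variety of dimension $d\geq1$ over $K$. Fix a normal projective birational
model of $X$ and an ample divisor $H$ on it. A dominant rational self-map $f$ of $X$ has a degree
$\deg f=f^*H\cdot H^{d-1}$ and a \emph{dynamical degree}
\begin{equation}
  \lambda(f)=\lim_{n\to+\infty}(\deg f^n)^{1/n}\geq1 .
\end{equation}
The limit exists and is independent of the model and of $H$ (see \cite{Dan20}). In particular it is invariant under
conjugation. As for surfaces, we call $f$ \emph{loxodromic} if $\lambda(f)>1$. We call $f$ \emph{bounded} if the
sequence $(\deg f^n)_{n\geq0}$ is bounded.

\subsection{Automorphisms with orbits meeting infinitely many times}
Let $\N=\{0,1,2,\dots\}$. For an endomorphism $f$ of $X$ and $x\in X(K)$, put $\OO_{f,+}(x)=\{f^n(x):n\in\N\}$. If $f$
is an automorphism, put also $\OO_f(x)=\{f^n(x):n\in\Z\}$.

Ghioca, Tucker and Zieve \cite{GTZ08,GTZ12} proved that two complex polynomials of degree at least $2$ have a common
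iterate as soon as two of their orbits have infinite intersection. Pakovich \cite{Pak26} recently extended this to
rational functions. In dimension two, Abboud \cite[Theorem 1.1]{Abb24} proved the same statement for loxodromic
automorphisms of normal affine surfaces. His proof relies on valuations at infinity and on the action of the plane
Cremona group on a hyperbolic space, so it is tied to dimension two. In higher dimension, Ghioca and Nguyen \cite{GN17}
treated affine maps of vector spaces and of semiabelian varieties for which no eigenvalue is a root of unity.

We extend Abboud's theorem to all varieties.

\begin{thm}\label{thm:main}
  Let $X$ be an irreducible variety over $K$, let $f,g$ be loxodromic automorphisms of $X$ and let $x,y\in X(K)$.
  Suppose that $\OO_f(x)$ is Zariski dense and that $\OO_f(x)\cap\OO_g(y)$ is infinite. Then $f^N=g^M$ for some
  $N,M\in\Z\setminus\{0\}$.
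\end{thm}

A loxodromic automorphism of a normal affine surface has no invariant curve (see \cite[\S7.1]{Abb24}), so all its
infinite orbits are dense. Hence Theorem \ref{thm:main} contains \cite[Theorem 1.1]{Abb24}. In dimension three the
density hypothesis cannot be omitted (Example \ref{ex:density}). Abboud also has results for surfaces in positive
characteristic. We do not recover them, and in fact Theorem \ref{thm:main} is false for affine threefolds in positive
characteristic (Example \ref{ex:char-p}).

Theorem \ref{thm:main} follows from a criterion that involves neither dynamical degrees nor invertibility.

\begin{thm}\label{thm:etale}
  Let $X$ be an irreducible variety of positive dimension over $K$, let $f,g$ be finite \'etale endomorphisms of $X$
  and let $x,y\in X(K)$. Suppose that $\OO_{f,+}(x)$ is Zariski dense. Then $\OO_{f,+}(x)\cap\OO_{g,+}(y)$ is infinite
  if and only if there are a point $z$ in this intersection and integers $N,M\geq1$ such that one of the following
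  holds.
  \begin{enumerate}
    \item $f^N=g^M$.
    \item $f^N(z)=g^M(z)$, and there is an integer $c\geq2$ with
      \begin{equation}\label{eq:BS}
        g^M\circ f^N=f^{cN}\circ g^M\qquad\text{or}\qquad f^N\circ g^M=g^{cM}\circ f^N .
      \end{equation}
  \end{enumerate}
\end{thm}

The model for case (2) is $f(v)=v+1$, $g(v)=2v$ on the affine line. This case occurs in every dimension (Example
\ref{ex:torus}). The first relation in \eqref{eq:BS} forces $f$ to be an automorphism with $\lambda(f)=1$, because the
topological and dynamical degrees are invariant under finite semiconjugacy \cite{DN11,Dan20}. The second one does the
same for $g$. So only case (1) occurs for two loxodromic finite \'etale endomorphisms.

For automorphisms we can often exclude case (2) without assuming that the maps are loxodromic.

\begin{thm}\label{thm:no-lox}
  Let $X$ be an irreducible variety of dimension at least $2$ over $K$, let $f,g$ be automorphisms of $X$ and let
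  $x,y\in X(K)$. Suppose that $\OO_f(x)$ is Zariski dense and that $\OO_f(x)\cap\OO_g(y)$ is infinite. Then $f^N=g^M$
  for some $N,M\in\Z\setminus\{0\}$ in each of the following cases.
  \begin{enumerate}
    \item $X$ is a surface.
    \item $X$ is projective.
    \item The smooth projective models of $X$ are not rationally connected.
    \item Each of $f,g$ is either loxodromic or bounded.
  \end{enumerate}
\end{thm}

We expect the conclusion to hold without any of the conditions (1)--(4), but we do not prove this. By Theorem
\ref{thm:etale} and Lemma \ref{lem:bounded}, a counterexample would require an unbounded automorphism $h$ that is
conjugate to $h^c$ for some $c\geq2$.

\subsection{Strategy of proof}
We begin with the $p$-adic method of Bell, Ghioca and Tucker \cite{BGT10}. After passing to iterates, the two orbits
start at the same point $z$ and are interpolated by analytic arcs $F,G:\Z_p\to X(\Q_p)$. As the orbits meet infinitely
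often, the arcs locally coincide: $F=G\circ\phi$ for an analytic function $\phi$. We have to find the integral points on
the graph of $\phi$, and interpolation alone says very little about this function.

Each integral point $(n,m)$ gives a germ of biholomorphism $g^{-m}\circ f^n$ that fixes $z$ and preserves the arc. If
$\phi$ is not linear, one of these germs acts on the arc with a multiplier that is not a root of unity. We transport the
Taylor series of the arc by a field isomorphism $\Qpb\simeq\C$. Such an isomorphism is discontinuous, but the invariance
of the arc and Baker's theorem force the transported series to converge. The analytic continuation of the resulting
complex curve is a Riemann surface, and finite \'etale maps induce coverings between Riemann surfaces of this kind. By
the uniformisation theorem, there is a single coordinate on the arc in which all the germs $g^{-m}\circ f^n$ are
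M\"obius transformations.

This last statement only involves formal power series, so it can be transported back to $\Qpb$. There it yields a
Schwarzian differential equation for $\phi$. We solve the equation and find the integral points with Lang's theorem on
curves in $\Gm^2$.

\subsection{A dynamical Mordell--Lang style result}
The argument determines the times at which two orbits meet, whatever their Zariski closures. For integers $c\geq1$ and
$k\geq0$ put $[k]_c=1+c+\dots+c^{k-1}$, so that $[0]_c=0$ and $[k]_1=k$.

\begin{thm}\label{thm:return}
  Let $f,g$ be finite \'etale endomorphisms of a variety $X$ over $K$, and let $x,y\in X(K)$ be such that
  $\OO_{f,+}(x)$ and $\OO_{g,+}(y)$ are infinite. Then $\{(n,m)\in\N^2:f^n(x)=g^m(y)\}$ is the union of a finite set
  and of finitely many sets of the form
  \begin{equation}\label{eq:families}
    \{(n_0+N[k]_c,\ m_0+Mk):k\in\N\}\quad\text{or}\quad\{(n_0+Nk,\ m_0+M[k]_c):k\in\N\},
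  \end{equation}
  where $n_0,m_0\geq0$ and $N,M,c\geq1$ are integers.
\end{thm}

This solves the orbit intersection problem studied in \cite{GN17} for any two finite \'etale maps. An extension to all
endomorphisms would imply the dynamical Mordell--Lang conjecture for affine varieties (Remark \ref{rmk:DML}).

\section{Some preparations}\label{sec:prep}

\subsection{Technical lemmas}
A \emph{system} over a field of characteristic zero, not necessarily algebraically closed, is a tuple $(X,f,g,x,y)$.
Here $X$ is a variety, $f,g$ are finite \'etale endomorphisms of $X$, and $x,y$ are rational points with $\OO_{f,+}(x)$
and $\OO_{g,+}(y)$ infinite. Its \emph{return set} is
\begin{equation}
  R=\{(n,m)\in\N^2:f^n(x)=g^m(y)\}.
\end{equation}
Since the orbits are infinite, two distinct elements of $R$ differ in both coordinates. In particular only finitely many
elements of $R$ have a coordinate below a given bound.

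Let $(n_0,m_0)\in R$ and $z=f^{n_0}(x)$. We call the first set in \eqref{eq:families} a \emph{family} if
\begin{equation}\label{eq:family-f}
  g^M\big(f^{jN}(z)\big)=f^{(cj+1)N}(z)\qquad\text{for all }j\in\N .
\end{equation}
We call the second set in \eqref{eq:families} a family if
\begin{equation}\label{eq:family-g}
  f^N\big(g^{jM}(z)\big)=g^{(cj+1)M}(z)\qquad\text{for all }j\in\N .
\end{equation}
Since $[k+1]_c=c[k]_c+1$, every family is contained in $R$. We say that the system is \emph{tame} if $R$ is the union of
a finite set and of finitely many families. Tameness is unaffected by extension of the base field. Our goal is to show
that every system is tame.

A \emph{box} is a coset $\mathcal B$ of a subgroup $a\Z\times b\Z$ of $\Z^2$, with $a,b\geq1$. For
$(n_0,m_0)\in R\cap\mathcal B$ and $z=f^{n_0}(x)$, we call $(X,f^a,g^b,z,z)$ a \emph{restriction} of the system to
$\mathcal B$.

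\begin{lemma}\label{lem:boxes}
  Suppose that $\Z^2$ is covered by finitely many boxes $\mathcal B$ such that either $R\cap\mathcal B$ is finite or
  some restriction to $\mathcal B$ is tame. Then the system is tame.
\end{lemma}
\begin{proof}
  The map $(n,m)\mapsto(n_0+an,m_0+bm)$ sends the return set of the restriction onto the set of
  $(n,m)\in R\cap\mathcal B$ with $n\geq n_0$ and $m\geq m_0$. This set has finite complement in $R\cap\mathcal B$. The
  same map sends families to families.
\end{proof}

\begin{lemma}\label{lem:smooth}
  If all systems with $X$ smooth are tame, then all systems are tame.
\end{lemma}
\begin{proof}
  As $f$ and $g$ are \'etale, the regular locus and the reduced singular locus of $X$ are equal to their
  scheme-theoretic preimages under $f$ and $g$. Hence $f,g$ restrict to finite \'etale endomorphisms of both loci. If
  $R\neq\emptyset$, the points $x,y$ lie in the same locus. We conclude by induction on $\dim X$.
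\end{proof}

\subsection{\texorpdfstring{$p$}{p}-adic interpolation}
We write $\Z_p\langle s\rangle$ for the ring of power series over $\Z_p$ whose coefficients tend to $0$, and similarly
in several variables. By Strassmann's theorem, a nonzero series in one variable over a finite extension of $\Q_p$ whose
coefficients tend to $0$ has finitely many zeros in $\Z_p$.

\begin{thm}[{\cite[Theorem 1]{Poo14}}]\label{thm:poonen}
  Let $p\geq3$ and $v=(v_1,\dots,v_d)$. If $h\in\Z_p\langle v\rangle^d$ satisfies $h(v)\equiv v \bmod p$, there is an
  element $h^s(v)$ of $\Z_p\langle v,s\rangle^d$ whose value at each $s\in\N$ is the $s$-th iterate of $h$.
\end{thm}

Let $p\geq3$. We say that a system $(X,f,g,z,z)$ over $\Q_p$ is \emph{matched} if $X$ is smooth and there exist
\begin{enumerate}
  \item injective locally analytic immersions $F,G:\Z_p\to X(\Q_p)$ with
    \begin{equation}
      F(0)=G(0)=z,\qquad F(s+1)=f(F(s)),\qquad G(t+1)=g(G(t));
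    \end{equation}
  \item a series $\phi\in\Z_p\langle s\rangle$ that induces an isometric bijection of $\Z_p$, with $F=G\circ\phi$.
\end{enumerate}
In that case $\phi(0)=0$, the derivative $\phi'$ has no zero in $\Z_p$, and
\begin{equation}\label{eq:graph}
  R=\{(n,m)\in\N^2:m=\phi(n)\}.
\end{equation}

\begin{prop}\label{prop:matched}
  If all matched systems are tame, then all systems are tame.
\end{prop}
\begin{proof}
  Let $(X,f,g,x,y)$ be a system. By Lemma \ref{lem:smooth} we may assume that $X$ is smooth. The first step follows
  \cite{BGT10}. The system has a model over a finitely generated subring of the base field, consisting of a smooth
  quasiprojective scheme $\mathcal X$, two finite \'etale endomorphisms and two sections. By the embedding theorem of
  Cassels \cite{Cas76}, this ring embeds into $\Z_p$ for some $p\geq3$. So we may assume that the model is over $\Z_p$
  and the system is over $\Q_p$.

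  The completed local ring of $\mathcal X$ at a point of $\mathcal X(\F_p)$ is $\Z_p[[\xi_1,\dots,\xi_d]]$. The
  coordinates $v=\xi/p$ identify the residue disc of that point with $\Z_p^d$. An \'etale endomorphism that fixes the
  point acts on the disc by an element of $\Z_p\langle v\rangle^d$ whose reduction modulo $p$ is an invertible affine
  map. Hence one of its iterates is congruent to the identity modulo $p$.

  As $\mathcal X(\F_p)$ is finite, there is $a\geq1$ such that $f^a$ and $g^a$ are idempotent on $\mathcal X(\F_p)$,
  and each of them is congruent to the identity on every residue disc that it preserves. Cover $\Z^2$ by the cosets of
  $a\Z\times a\Z$. In each coset that has infinite intersection with $R$, choose $(n_0,m_0)\in R$ with $n_0,m_0\geq a$.
  The residue disc of $z=f^{n_0}(x)=g^{m_0}(y)$ is then preserved by both $f^a$ and $g^a$. By Lemma \ref{lem:boxes}, we
  may therefore assume that $x=y=z$ and that Theorem \ref{thm:poonen} applies to $f$ and $g$ on the residue disc of $z$.

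  Put $F(s)=f^s(z)$ and $G(t)=g^t(z)$. The identity $F(s+s')=f^s(F(s'))$ holds on $\N^2$, hence on $\Z_p^2$.
  Differentiating it in $s'$ shows that if $F'$ has one zero, then $F'$ vanishes identically. This is impossible because
  the orbit of $z$ is infinite. So $F$ is an immersion, and so is $G$.

  Let $(s_0,t_0)\in\Z_p^2$ be an accumulation point of $R$. Then $F(s_0)=G(t_0)$. Choose a coordinate $G_i$ with
  $G_i'(t_0)\neq0$. It has an analytic local inverse, so $\phi=G_i^{-1}\circ F_i$ is given by a convergent power series
  near $s_0$, and $\phi(s_0)=t_0$. For every $(n,m)\in R$ close to $(s_0,t_0)$ we have $m=\phi(n)$ and
  $F(n)=G(\phi(n))$. There are infinitely many such $n$, so $F=G\circ\phi$ near $s_0$. In particular $\phi'(s_0)\neq0$.
  For $e$ large we have
  \begin{equation}
    \phi(s_0+p^es)=t_0+p^e\phi'(s_0)\big(s+p\,r(s)\big)\quad\text{with } r\in\Z_p\langle s\rangle .
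  \end{equation}
  Let $e'$ be the valuation of $p^e\phi'(s_0)$. For $e$ large, $\phi$ maps $s_0+p^e\Z_p$ bijectively onto
  $t_0+p^{e'}\Z_p$ and multiplies all distances by $p^{e-e'}$, and $G$ is injective on the second disc. The integral
  points of the product of the two discs form a box. If $(n_0,m_0)\in R$ lies in this box, the corresponding restriction
  is matched, by means of
  \begin{equation}\label{eq:rescale}
    F(n_0+p^es),\qquad G(m_0+p^{e'}t),\qquad p^{-e'}\big(\phi(n_0+p^es)-m_0\big).
  \end{equation}
  Every other point of $\Z_p^2$ lies in a product of two discs that contains only finitely many points of $R$. Since
  $\Z_p^2$ is compact, Lemma \ref{lem:boxes} applies.
\end{proof}

\subsection{Diophantine results}
Lang \cite{Lan60} proved that, in characteristic zero, an irreducible curve in $\Gm^2$ containing infinitely many points
of a finitely generated subgroup is a translate of a subtorus. We only need the case of the graph of a M\"obius
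transformation.

\begin{thm}[Lang]\label{thm:lang}
  Let $\Gamma$ be a finitely generated subgroup of $K^\times$ and let $T$ be a M\"obius transformation over $K$. If
  $T(\gamma)\in\Gamma$ for infinitely many $\gamma\in\Gamma$, then $T(\zeta)$ is a constant multiple of $\zeta$ or of
  $\zeta^{-1}$.
\end{thm}

We also use that the unit group of an integral domain of finite type over $\Z$ is finitely generated
\cite[Chapter 2, \S7]{Lan83}. Finally, we need the following standard consequence of the theory of linear forms in
logarithms \cite[Theorem 3.1]{Bak75}.

\begin{thm}[Baker]\label{thm:baker}
  Let $\mu,\omega\in\C$ be algebraic numbers of modulus $1$. There are $\gamma,\tau>0$ such that
  $|\mu^k-\omega|\geq\gamma k^{-\tau}$ for every $k\geq1$ with $\mu^k\neq\omega$.
\end{thm}

\section{Formal curves and their analytic continuation}\label{sec:curves}

\subsection{Convergence of invariant formal curves}
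The next proposition is a variant of the theorems of Siegel \cite{Sie42} and P\"oschel \cite{Pos86}. The use of Baker's
theorem to control small divisors is classical as well (see \cite{HY83}). We have to allow resonances and Jordan blocks,
so we give a proof, based on Siegel's counting argument.

\begin{prop}\label{prop:convergence}
  Let $w$ be a germ of biholomorphism of $(\C^d,0)$ such that every eigenvalue of $D_0w$ of modulus $1$ is algebraic.
  Let $\Phi(\zeta)=\sum_{k\geq1}\Phi_k\zeta^k$ be a formal series with $\Phi_k\in\C^d$ and $\Phi_1\neq0$. Suppose that
  $w(\Phi(\zeta))=\Phi(\mu\zeta)$, where $\mu\in\C^\times$ is not a root of unity. Then $\Phi$ converges near $0$.
\end{prop}

By a \emph{tree} we mean a finite plane rooted tree in which every internal vertex has at least two children. For a
vertex $\mathsf v$, let $k(\mathsf v)$ be the number of leaves below $\mathsf v$.

\begin{lemma}\label{lem:trees}
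  Let $D>0$, and let $E$ be a set of positive integers such that distinct elements of $E\cup\{0\}$ differ by at least
  $D$. A tree with $k$ leaves has at most $2k/D$ internal vertices $\mathsf v$ with $k(\mathsf v)\in E$.
\end{lemma}
\begin{proof}
  Call these vertices marked. They form a forest for the ancestor relation. Assign to each marked vertex $\mathsf v$ the
  leaves that lie below $\mathsf v$ but below none of its proper marked descendants. These sets of leaves are disjoint.
  If $\mathsf v$ has no child in the forest, it receives $k(\mathsf v)\geq D$ leaves. If it has exactly one child
  $\mathsf v'$, it receives $k(\mathsf v)-k(\mathsf v')$ leaves; this number is positive, hence at least $D$. So at most
  $k/D$ marked vertices have fewer than two children. In a forest, the vertices with at least two children are no more
  numerous than those with none.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convergence}]
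  Write $w(v)=Lv+\sum_{r\geq2}Q_r(v,\dots,v)$, where $Q_r$ is $r$-linear and $\|Q_r\|\leq C^r$ for some $C\geq1$. For
  $k\geq2$ the functional equation gives
  \begin{equation}\label{eq:recursion}
    (\mu^k-L)\Phi_k=\sum_{r\geq2}\ \sum_{k_1+\dots+k_r=k}Q_r(\Phi_{k_1},\dots,\Phi_{k_r}).
  \end{equation}
  Let $\mu_1,\dots,\mu_d$ be the eigenvalues of $L$. One of them is $\mu$, because $L\Phi_1=\mu\Phi_1$. Since the powers
  of $\mu$ are distinct, there is $k_0\geq1$ such that $\mu^k-L$ is invertible for $k>k_0$. Put
  \begin{equation}
    \delta_j(k)=
    \begin{cases}
      \max\big(1,|\mu^k-\mu_j|^{-1}\big)&\text{if }|\mu|=|\mu_j|=1\text{ and }\mu^k\neq\mu_j,\\
      1&\text{otherwise.}
    \end{cases}
  \end{equation}
  There is $C_1\geq1$ such that
  \begin{equation}
    \|(\mu^k-L)^{-1}\|\leq b(k):=C_1\,\delta_1(k)\cdots\delta_d(k)\qquad\text{for }k>k_0 .
  \end{equation}
  Indeed, for $|\mu|=1$ this follows from Cramer's rule, and for $|\mu|\neq1$ the inverse tends to $0$ or to $-L^{-1}$.

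  Fix $a_1>0$ and define, for $k\geq2$,
  \begin{equation}
    a_k=b(k)\sum_{r\geq2}C^r\sum_{k_1+\dots+k_r=k}a_{k_1}\cdots a_{k_r}.
  \end{equation}
  Then $a_k\geq a_1^k$. So if $a_1$ is large enough, $\|\Phi_k\|\leq a_k$ for $k\leq k_0$, and then for all $k$ by
  \eqref{eq:recursion} and induction. Expanding the recursion gives
  \begin{equation}
    a_k=a_1^k\sum_{\mathcal T}C^{e(\mathcal T)}\prod_{\mathsf v}b(k(\mathsf v)).
  \end{equation}
  Here $\mathcal T$ runs through the trees with $k$ leaves, $e(\mathcal T)$ is the number of edges, and $\mathsf v$ runs
  through the internal vertices of $\mathcal T$. Such a tree has fewer than $k$ internal vertices and fewer than $2k$
  edges. There are at most $4^e$ plane rooted trees with $e$ edges, so the sum has at most $16^k$ terms. It is therefore
  enough to find $C_2$ such that, for all $k$, $\mathcal T$ and $j$,
  \begin{equation}\label{eq:siegel}
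    \sum_{\mathsf v}\log\delta_j(k(\mathsf v))\leq C_2k .
  \end{equation}

  We may assume that $|\mu|=|\mu_j|=1$, so that $\mu$ and $\mu_j$ are algebraic. Choose $\gamma,\tau$ such that Theorem
  \ref{thm:baker} holds for $\omega=1$ and for $\omega=\mu_j$. For $\rho\geq1$ let $E_\rho=\{l\geq1:\delta_j(l)>\rho\}$.
  If $l\in E_\rho$, then $l>(\gamma\rho)^{1/\tau}$. If $l<l'$ both lie in $E_\rho$, then
  $0<|\mu^{l'-l}-1|<2/\rho$, so $l'-l>(\gamma\rho/2)^{1/\tau}$. Lemma \ref{lem:trees} now gives
  \begin{equation}
    \sum_{\mathsf v}\log\delta_j(k(\mathsf v))
    =\int_1^\infty\#\{\mathsf v:k(\mathsf v)\in E_\rho\}\,\frac{d\rho}{\rho}
    \leq2k\int_1^\infty\Big(\frac{2}{\gamma\rho}\Big)^{1/\tau}\frac{d\rho}{\rho}.
  \end{equation}
  The last integral is finite, which proves \eqref{eq:siegel}.
\end{proof}

The hypothesis on the eigenvalues will be arranged by the following lemma.

\begin{lemma}\label{lem:iota}
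  Let $\mu_1,\dots,\mu_d\in\Qpb$. There is a field isomorphism $\iota:\Qpb\to\C$ such that $|\iota(\mu_j)|\neq1$ for
  every $\mu_j$ that is transcendental over $\Q$.
\end{lemma}
\begin{proof}
  Embed $\overline\Q\subset\Qpb$ into $\C$ and let $V=\spec\overline\Q[\mu_1,\dots,\mu_d]$. The regular part of $V(\C)$
  is a connected complex manifold. A transcendental $\mu_j$ is a nonconstant holomorphic function on it, so the closed
  set $\{|\mu_j|=1\}$ is nowhere dense. The countably many proper closed subvarieties defined over $\overline\Q$ are
  also nowhere dense. By Baire's theorem some point avoids all these sets. It defines an embedding
  $\overline\Q(\mu_1,\dots,\mu_d)\to\C$ with the required property. This embedding extends to an isomorphism, because
  $\Qpb$ and $\C$ are algebraically closed and have the cardinality of the continuum, while the subfield is countable.
\end{proof}

\subsection{Uniformisation}
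We now attach to a germ of curve a coordinate that is compatible with all finite \'etale maps.

\begin{prop}\label{prop:uniformisation}
  Let $Y$ be a complex manifold and let $\Phi:(\C,0)\to Y$ be a germ of holomorphic immersion. There is a germ of
  biholomorphism $\chi$ of $(\C,0)$ with the following property. Let $h_1,h_2:Y\to Y$ be proper local biholomorphisms,
  and let $v$ be a germ of biholomorphism of $(\C,0)$ such that
  \begin{equation}\label{eq:same-germ}
    h_1\circ\Phi=h_2\circ\Phi\circ v .
  \end{equation}
  Then $\chi\circ v\circ\chi^{-1}$ is a M\"obius transformation.
\end{prop}
\begin{proof}
  We use the classical construction of analytic continuation by germs. Let $\mathcal G$ be the set of all germs of
  smooth complex curves in $Y$, at all points of $Y$. For each locally closed one-dimensional submanifold $C\subset Y$,
  we use as a chart the map $C\to\mathcal G$ that sends a point to the germ of $C$ at that point. Two such charts
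  overlap on an open subset of each, and the transition map is the identity.

  The space $\mathcal G$ is Hausdorff. Indeed, germs at different points are separated by the continuous projection
  $\mathcal G\to Y$. Two distinct germs at the same point have representatives that meet only at that point, and the
  corresponding charts are disjoint. So the connected components of $\mathcal G$ are Riemann surfaces (they are second
  countable by Rad\'o's theorem).

  Let $h:Y\to Y$ be a proper local biholomorphism. It is a finite covering of a union of components of $Y$. Taking
  images of germs defines a holomorphic map $h_*:\mathcal G\to\mathcal G$. If an open set $U\subset Y$ is evenly covered
  by $h$, then the set of germs at points of $U$ is evenly covered by $h_*$. Therefore $h_*$ maps each component of
  $\mathcal G$ onto a component of $\mathcal G$ by a covering map.

  The immersion $\Phi$ lifts to a germ of biholomorphism $\tilde\Phi$ from $(\C,0)$ to a component $\Sigma$ of
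  $\mathcal G$. Let $\pi:\Omega\to\Sigma$ be a universal covering with $\pi(0)=\tilde\Phi(0)$, where $\Omega$ is the
  Riemann sphere, the plane or the unit disc. Define $\chi$ by $\pi\circ\chi=\tilde\Phi$ and $\chi(0)=0$.

  Equation \eqref{eq:same-germ} gives $h_{1*}\circ\tilde\Phi=h_{2*}\circ\tilde\Phi\circ v$. In particular
  $h_{1*}\circ\pi$ and $h_{2*}\circ\pi$ take the same value at $0$, so they are universal coverings of the same
  component of $\mathcal G$. Hence $h_{1*}\circ\pi=h_{2*}\circ\pi\circ T$ for an automorphism $T$ of $\Omega$ that fixes
  $0$. As $h_{2*}\circ\pi$ is injective near $0$, we get $T\circ\chi=\chi\circ v$. Every automorphism of $\Omega$ is a
  M\"obius transformation.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:etale} and \ref{thm:return}}\label{sec:proof}

The three theorems follow from the next statement.

\begin{thm}\label{thm:tame}
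  Every system is tame.
\end{thm}

By Proposition \ref{prop:matched} it is enough to consider a matched system $(X,f,g,z,z)$ over $\Q_p$, with its maps
$F,G,\phi$. We may assume that its return set $R$ is infinite.

\subsection{A differential equation}
The Schwarzian derivative of a series $u$ is $Su=u'''/u'-\frac32(u''/u')^2$. It satisfies
$S(u\circ v)=(Su\circ v)\,v'^2+Sv$. Over a field of characteristic zero, two formal changes of coordinate at $0$ have
the same Schwarzian derivative if and only if they differ by left composition with a M\"obius transformation.

\begin{prop}\label{prop:ode}
  There are $A,B\in\Qpb$ such that $S\phi+B\phi'^2=A$ on $\Z_p$.
\end{prop}
\begin{proof}
  If $\phi'$ is constant, take $A=B=0$. Assume that it is not. For $(n,m)\in R$, consider the formal series
  \begin{equation}
    u_n(s)=\phi^{-1}\big(\phi(s+n)-m\big)\in s\,\Q_p[[s]],\qquad u_n'(0)=\phi'(n)/\phi'(0).
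  \end{equation}
  Let $\hat F\in X(\Q_p[[s]])$ be the Taylor expansion of $F$ at $0$. We have
  $f^n(F(s))=G(\phi(s+n))=g^m\big(G(\phi(s+n)-m)\big)$, and therefore
  \begin{equation}\label{eq:formal}
    f^n\circ\hat F=g^m\circ\hat F\circ u_n .
  \end{equation}

  The function $\phi'$ takes each value finitely many times on $\Z_p$, and $\Q_p$ contains finitely many roots of unity.
  So there is $(n_1,m_1)\in R$ such that $\mu=u_{n_1}'(0)$ is not a root of unity. Then $u_{n_1}$ is formally
  linearisable: there is $\psi\in s+s^2\Q_p[[s]]$ with $\psi\circ u_{n_1}=\mu\psi$. Put $\Phi=\hat F\circ\psi^{-1}$ and
  $v_n=\psi\circ u_n\circ\psi^{-1}$. Then $v_{n_1}(\zeta)=\mu\zeta$, and \eqref{eq:formal} becomes
  \begin{equation}\label{eq:formal2}
    f^n\circ\Phi=g^m\circ\Phi\circ v_n\qquad\text{for all }(n,m)\in R .
  \end{equation}

  Apply Lemma \ref{lem:iota} to the eigenvalues of the automorphism $(D_zg^{m_1})^{-1}\circ D_zf^{n_1}$ of $T_zX$. By
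  means of $\iota$, we regard $X,f,g,z$ and all the formal series above as defined over $\C$. Then $Y=X(\C)$ is a
  complex manifold, and $f,g$ are proper local biholomorphisms of $Y$. The identities \eqref{eq:formal2} remain true in
  $X(\C[[\zeta]])$. In a holomorphic chart of $Y$ centred at $z$, the curve $\Phi$ is a vector of formal power series,
  with $\Phi(0)=0$ and $\Phi'(0)\neq0$.

  For $(n,m)\in R$, let $w_n$ be the germ of biholomorphism of $(Y,z)$ such that $g^m\circ w_n=f^n$. By
  \eqref{eq:formal2},
  \begin{equation}\label{eq:wn}
    w_n\circ\Phi=\Phi\circ v_n .
  \end{equation}
  By the choice of $\iota$, Proposition \ref{prop:convergence} applies to $w_{n_1}$, so $\Phi$ converges. One coordinate
  of $\Phi$ is an invertible germ, so \eqref{eq:wn} shows that every $v_n$ converges too. We can thus apply Proposition
  \ref{prop:uniformisation} to \eqref{eq:formal2}. It gives a single germ $\chi$ such that
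  $T_n=\chi\circ v_n\circ\chi^{-1}$ is a M\"obius transformation for every $(n,m)\in R$.

  We now return to $\Qpb$ by means of $\iota^{-1}$, and regard $\chi$ as a formal series. Put $\theta=\chi\circ\psi$ and
  $\eta=\theta\circ\phi^{-1}$. Then $\theta\circ u_n=T_n\circ\theta$, that is
  \begin{equation}
    \eta\big(\phi(s+n)-m\big)=T_n(\theta(s)).
  \end{equation}
  Taking Schwarzian derivatives at $s=0$ gives
  \begin{equation}
    S\eta(0)\,\phi'(n)^2+S\phi(n)=S\theta(0).
  \end{equation}
  The constants $A=S\theta(0)$ and $B=S\eta(0)$ do not depend on $n$. So the series
  $\phi'\phi'''-\frac32\phi''^2+B\phi'^4-A\phi'^2$ has infinitely many zeros in $\Z_p$. By Strassmann's theorem it is
  zero.
\end{proof}

\subsection{Integral points on the graph}
\begin{proof}[Proof of Theorem \ref{thm:tame}]
  Write $A=-\alpha^2/2$ and $B=-\beta^2/2$ with $\alpha,\beta\in\Qpb$. Since $\phi$ is an isometry, every restriction of
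  the system to a coset of $p^e\Z\times p^e\Z$ is again matched, by \eqref{eq:rescale} with $e'=e$. The rescaled
  function satisfies the equation of Proposition \ref{prop:ode} with $(\alpha,\beta)$ replaced by
  $(p^e\alpha,p^e\beta)$. By Lemma \ref{lem:boxes} we may therefore assume that $|\alpha|,|\beta|\leq|p|$, with $R$ still
  infinite.

  Put $E_\alpha(s)=(\exp(\alpha s)-1)/\alpha$ if $\alpha\neq0$, and $E_0(s)=s$. The series $E_\alpha$ and $E_\beta$
  converge and are injective on $\Z_p$. We have $SE_\alpha=A$ and $SE_\beta=B$, so Proposition \ref{prop:ode} says that
  $S(E_\beta\circ\phi)=SE_\alpha$. Hence there are $\kappa,\nu\in\Qpb$ with $\kappa\neq0$ such that
  \begin{equation}\label{eq:solution}
    E_\beta(t)\big(1+\nu E_\alpha(s)\big)=\kappa E_\alpha(s)\qquad\text{for }t=\phi(s).
  \end{equation}
  This is an identity between series that converge on $\Z_p$, so it holds for all $s\in\Z_p$. It keeps the same form if
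  we exchange $(f,s,\alpha)$ and $(g,t,\beta)$. From now on we only use \eqref{eq:graph}, \eqref{eq:solution} and the
  relation $F(s)=G(t)$ for $t=\phi(s)$. So, by symmetry, there are three cases.

  \smallskip\noindent\emph{Case 1: $\alpha\beta\neq0$.}
  By \eqref{eq:solution}, $\exp(\beta\phi(s))=T(\exp(\alpha s))$ for a M\"obius transformation $T$ with $T(1)=1$. Since
  $R$ is infinite, Theorem \ref{thm:lang} applies to the group generated by $\exp\alpha$ and $\exp\beta$. It gives
  $T(\zeta)=\zeta^{\pm1}$. So $\beta\phi(s)=\pm\alpha s$, and $\phi$ is linear.

  \smallskip\noindent\emph{Case 2: $\alpha=\beta=0$.}
  For $(n,m)\in R\setminus\{(0,0)\}$ we have $1/n+\nu=\kappa/m$. Two such equations show that $\kappa,\nu\in\Q$. Letting
  $n,m$ tend to infinity in $\R$ gives $\nu=0$. So $\phi$ is linear again.

  \smallskip
  In both cases $\phi(s)=Ms/N$ with $N,M\geq1$ coprime, and $R=\{(kN,kM):k\in\N\}$. Moreover
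  $g^M(F(jN))=G((j+1)M)=F((j+1)N)$ for all $j\in\N$. This is \eqref{eq:family-f} with $c=1$, so $R$ is a family.

  \smallskip\noindent\emph{Case 3: $\alpha=0$ and $\beta\neq0$.}
  Put $\nu'=\nu+\beta\kappa\neq\nu$. Then \eqref{eq:solution} reads
  \begin{equation}
    \exp(\beta\phi(s))\,(1+\nu s)=1+\nu's .
  \end{equation}
  The number $b=\exp\beta$ is not a root of unity. For $(n,m)\in R$ we get
  $(1+\nu n)(\nu'-\nu b^m)=\nu'-\nu$. So $b^m$ and $\nu'-\nu b^m$ are units of the ring
  $\Z[b^{\pm1},\nu,\nu',(\nu'-\nu)^{-1}]$. If $\nu\nu'\neq0$, this contradicts Theorem \ref{thm:lang} for
  $T(\zeta)=\nu'-\nu\zeta$. Hence exactly one of $\nu,\nu'$ is zero. If $\nu'=0$, we replace $(\beta,b)$ by
  $(-\beta,b^{-1})$. In either case there is $u\in\Qpb^\times$ such that
  \begin{equation}\label{eq:exp}
    s+u=u\exp(\beta\phi(s))\qquad\text{for all }s\in\Z_p .
  \end{equation}
  Consequently $R=\{(n,m)\in\N^2:n=u(b^m-1)\}$.

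  Let $\sigma$ be any automorphism of the abstract field $\Qpb$. For $(n,m)\in R$ we have
  \begin{equation}
    \sigma(b)^m=1+\frac{u}{\sigma(u)}(b^m-1).
  \end{equation}
  Theorem \ref{thm:lang}, for the group generated by $b$ and $\sigma(b)$, gives $\sigma(u)=u$. Since $\sigma$ is
  arbitrary, $u\in\Q$. It follows that $b^m\in\Q$ for all $(n,m)\in R$. Let $M_0\geq1$ generate the group
  $\{m\in\Z:b^m\in\Q\}$, and put $c_0=b^{M_0}$. Infinitely many positive powers of $c_0$ have bounded denominators, so
  $c_0\in\Z$. Also $|c_0|\geq2$, because $b$ is not a root of unity.

  For $k\geq1$, the condition $u(c_0^k-1)\in\N$ depends only on the parity of $k$ and on the class of $c_0^k$ modulo the
  denominator of $u$. So it is eventually periodic in $k$, with some even period $l$. Put $M=lM_0$ and
  $c=b^M=c_0^l\geq2$. Then $R$ is the union of a finite set and of finitely many sets
  $\{(n_k,m_0+kM):k\in\N\}$, where $n_k+u=c^k(n_0+u)$.

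  It remains to check that such a set is a family. The integer $N=n_1-n_0=(c-1)(n_0+u)$ satisfies $n_k=n_0+N[k]_c$. It
  is positive because the $n_k$ are distinct and nonnegative. For $j\in\N$, put $s=n_0+jN$ and $s'=n_0+(cj+1)N$. Then
  $s'+u=c(s+u)$, so \eqref{eq:exp} gives $\phi(s')=\phi(s)+M$. Therefore
  \begin{equation}
    g^M(F(s))=G(\phi(s)+M)=F(s'),
  \end{equation}
  which is \eqref{eq:family-f} at the point $F(n_0)$.
\end{proof}

\subsection{End of the proofs}\label{subsec:end}
Theorem \ref{thm:return} is contained in Theorem \ref{thm:tame}.

\begin{proof}[Proof of Theorem \ref{thm:etale}]
  Suppose that the intersection is infinite. Then $(X,f,g,x,y)$ is a system with infinite return set. By Theorem
  \ref{thm:tame} there are a point $z$ in the intersection and integers $N,M,c\geq1$ that satisfy \eqref{eq:family-f} or
  \eqref{eq:family-g}. Taking $j=0$ gives $f^N(z)=g^M(z)$.

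  Let $Z$ be the Zariski closure of $\OO_{f^N,+}(z)$. The closed set $Z\cup f(Z)\cup\dots\cup f^{N-1}(Z)$ contains all
  but finitely many points of $\OO_{f,+}(x)$, so it equals $X$. Hence $\dim Z=\dim X$ and $Z=X$.

  Assume \eqref{eq:family-f}. Then $g^M\circ f^N$ and $f^{cN}\circ g^M$ agree on the dense set $\OO_{f^N,+}(z)$, so they
  are equal. If $c=1$, the maps $g^M$ and $f^N$ themselves agree on this set, so $f^N=g^M$. Now assume
  \eqref{eq:family-g}. Then $\OO_{g^M,+}(z)$ is stable under $f^N$. It therefore contains $\OO_{f^N,+}(z)$ and is dense,
  and the same argument applies with $f$ and $g$ exchanged.

  Conversely, each of the conditions (1) and (2) implies \eqref{eq:family-f} or \eqref{eq:family-g}. So $f^n(x)$ lies in
  $\OO_{g,+}(y)$ for infinitely many $n$. These points are distinct because $\OO_{f,+}(x)$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
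  There are signs $\epsilon,\epsilon'$ such that $\OO_{f^\epsilon,+}(x)\cap\OO_{g^{\epsilon'},+}(y)$ is infinite. The
  closure $Z$ of $\OO_{f^\epsilon,+}(x)$ satisfies $f^\epsilon(Z)\subset Z$. As $f$ is an automorphism and $X$ is
  noetherian, $f(Z)=Z$. So $Z$ contains $\OO_f(x)$, and $Z=X$. We apply Theorem \ref{thm:etale} to $f^\epsilon$ and
  $g^{\epsilon'}$. Either $f$ and $g$ have a common iterate, or there are $N,M\geq1$ and $c\geq2$ such that
  \begin{equation}\label{eq:conjugate}
    f^N\text{ is conjugate to }f^{cN}\quad\text{or}\quad g^M\text{ is conjugate to }g^{cM}\quad\text{in }\Aut(X).
  \end{equation}
  In the second case $\lambda(f)^N=\lambda(f)^{cN}$ or $\lambda(g)^M=\lambda(g)^{cM}$, which is impossible for
  loxodromic maps.
\end{proof}

\section{Automorphisms conjugate to one of their powers}\label{sec:BS}

In this section we prove Theorem \ref{thm:no-lox}. Let $Y$ be an irreducible variety over $K$ and let $c\geq2$. We
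consider pairs $h,w\in\Bir(Y)$ with the following property:
\begin{itemize}
  \item[$(*)$] $whw^{-1}=h^c$, and no positive iterate of $h$ has a nonconstant invariant rational function.
\end{itemize}
This property is preserved if $h$ is replaced by a positive iterate. It also passes to the base of a fibration that is
preserved by $h$ and $w$.

\subsection{Bounded transformations}

\begin{lemma}\label{lem:bounded}
  If $(*)$ holds and $h$ is bounded, then $Y$ is a point or a rational curve.
\end{lemma}
\begin{proof}
  By Weil's regularisation theorem (\cite{Wei55}, see also \cite[\S1.2]{CC20}), an iterate of $h$ lies in the identity
  component of the automorphism group of some projective model of $Y$. So we may assume that $h$ generates a Zariski
  dense subgroup of a connected commutative algebraic group $A$ that acts faithfully on $Y$. There is no nonconstant
  $A$-invariant rational function, so $A$ has an open orbit by Rosenlicht's theorem. As $A$ is commutative and acts
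  faithfully, this orbit is free. We may thus assume that $Y=A$ and $h(v)=v+a$, where $\Z a$ is dense in $A$.

  The relation in $(*)$ reads $w(v+a)=w(v)+ca$. So the rational map $v\mapsto w(v)-cv$ is invariant under $h$, hence
  constant. Therefore multiplication by $c$ is birational on $A$, and $A$ has no nonzero point killed by $c$. In
  characteristic zero this means that $A$ is a vector group. It has a dense cyclic subgroup, so $\dim A\leq1$.
\end{proof}

\begin{lemma}\label{lem:lattice}
  Suppose that $Y$ is normal and projective, that $h,w$ are isomorphisms in codimension one, and that $whw^{-1}=h^c$.
  Then $h$ is bounded.
\end{lemma}
\begin{proof}
  The group of Weil divisors on $Y$ modulo algebraic equivalence is finitely generated. Let $\Z^r$ be its quotient by
  torsion. The maps $h$ and $w$ act on $\Z^r$, and $\deg h^n=(h^*)^nH\cdot H^{\dim Y-1}$. So it suffices to show that
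  $h^*\in\GL_r(\Z)$ has finite order.

  Let $\ell$ be a prime factor of $c$, and let $U$ be a positive power of $h^*$ that is congruent to the identity modulo
  $\ell$. For every $k\geq1$, the order of $U$ in $\GL_r(\Z/\ell^k\Z)$ is a power of $\ell$. It equals the order of
  $U^c$, because $U$ and $U^c$ are conjugate. So this order is $1$ for every $k$, and $U=\id$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:no-lox}}
Suppose that $f$ and $g$ have no common iterate. The proof of Theorem \ref{thm:main} gives \eqref{eq:conjugate} without
using dynamical degrees. Let $h$ be the map $f^N$ or $g^M$ that occurs there, and let $w\in\Aut(X)$ satisfy
$whw^{-1}=h^c$. We saw in the proof of Theorem \ref{thm:etale} that $h$ has a dense orbit. Then all its positive iterates
have a dense orbit, so $(*)$ holds on $X$. Since $\dim X\geq2$, Lemma \ref{lem:bounded} shows that $h$ is not bounded.
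We derive a contradiction in each case.

In case (4), $h$ is loxodromic or bounded. But $\lambda(h)=\lambda(h)^c$, so $h$ is bounded.

In case (2), $h$ and $w$ lift to automorphisms of the normalisation of $X$. So $h$ is bounded by Lemma
\ref{lem:lattice}.

In case (3), let $Y$ be the base of the maximal rationally connected fibration of a smooth projective model of $X$. It
has positive dimension, and it is not uniruled \cite{GHS03}. The fibration is canonical, so $h$ and $w$ induce
birational maps of $Y$ that satisfy $(*)$. By \cite[\S4]{PS14}, a variety that is not uniruled has a normal projective
model on which every birational self-map is an isomorphism in codimension one. Lemmas \ref{lem:lattice} and
\ref{lem:bounded} then show that $Y$ is a rational curve, which is absurd.

In case (1), we may assume by case (3) that $X$ is a rational surface. Blanc and D\'eserti \cite[Theorem E]{BD15} proved
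the following: if $h\in\Bir(\PP^2)$ has infinite order and $h^n$ is conjugate to $h^m$ with $|n|\neq|m|$, then $h$ is
conjugate to a map $(v_1,v_2)\mapsto(av_1,v_2+1)$. So $h$ is bounded. \qed

\section{Examples}\label{sec:examples}

\begin{ex}\label{ex:density}
  Let $h$ be a H\'enon map of $\A^2$, and let $v_0$ be a point that is not periodic under $h$. On $\A^2\times\A^1$, put
  $f(v,u)=(h(v),2u)$ and $g(v,u)=(h(v),3u)$. These automorphisms are loxodromic and have no common iterate. However, the
  point $(v_0,0)$ has the same infinite orbit under both. So Theorem \ref{thm:main} needs the density hypothesis.
\end{ex}

\begin{ex}\label{ex:torus}
  Let $X=\Gm^d$, and let $a\in X(K)$ have multiplicatively independent coordinates. Put $f(v)=av$ and $g(v)=v^c$ with
  $c\geq2$. Both maps are finite \'etale, the $f$-orbit of $a$ is dense, and $g^k(a)=f^{c^k-1}(a)$ for all $k\in\N$.
  They have no common iterate, since $f$ is invertible and $g$ is not. So case (2) of Theorem \ref{thm:etale}, and the
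  sets with $c\geq2$ in Theorem \ref{thm:return}, occur in every dimension.
\end{ex}

\begin{ex}\label{ex:char-p}
  Let $K$ be an algebraic closure of $K_0=\F_p(a,b,t)$, where $a,b,t$ are independent variables. We use the identity
  $(t+1)^n=t^n+1$ for $n=p^k$, a familiar source of counterexamples in positive characteristic; see \cite{CGLN24} for
  orbits of polynomials in one variable. Let $h(v_1,v_2)=(v_1^2v_2,v_1v_2)$ be the automorphism of $\Gm^2$ with matrix
  $P=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. On the affine threefold $X=\Gm^2\times\A^1$, put
  \begin{equation}
    f(v,u)=(h(v),\,tu),\qquad g(v,u)=\big(h(v),\,(t+1)(u+1)-1\big).
  \end{equation}
  These automorphisms are loxodromic. A relation $f^N=g^M$ would give $N=M$ and $t^N=(t+1)^N$, hence $N=0$. For
  $x=(a,b,1)$ and $y=(a,b,0)$ we have
  \begin{equation}
    f^n(x)=\big(h^n(a,b),\,t^n\big),\qquad g^n(y)=\big(h^n(a,b),\,(t+1)^n-1\big),
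  \end{equation}
  so $f^n(x)=g^n(y)$ whenever $n$ is a power of $p$.

  These common points are even Zariski dense. Otherwise, as they are defined over $K_0$, some nonzero polynomial
  $Q\in\F_p[a,b,t,v_1,v_2,u]$ would vanish at all of them. At $f^n(x)$, the monomial
  $a^{i_1}b^{i_2}t^{i_3}v_1^{j_1}v_2^{j_2}u^{j_3}$ becomes the monomial in $a,b,t$ with exponent
  \begin{equation}
    \big((i_1,i_2)+(j_1,j_2)P^n,\ i_3+nj_3\big).
  \end{equation}
  We have $\|jP^n\|\to\infty$ for every nonzero $j\in\Z^2$. So for $n$ large the monomials of $Q$ give distinct
  exponents, and $Q(f^n(x))\neq0$. Thus Theorem \ref{thm:main} fails in characteristic $p$.
\end{ex}

\begin{rmk}\label{rmk:DML}
  Let $h$ be an endomorphism of an affine variety $Y$, let $Q$ be a regular function on $Y$, and let $v_0$ be a point
  with infinite forward orbit. On $Y\times\A^1$, put
  \begin{equation}
    f(v,u)=(h(v),u),\qquad g(v,u)=\big(h(v),\,u+Q(h(v))-Q(v)\big).
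  \end{equation}
  Then $f^n(v_0,0)=g^m(v_0,Q(v_0))$ if and only if $n=m$ and $Q(h^n(v_0))=0$. A set of the form \eqref{eq:families} that
  lies in the diagonal is an arithmetic progression. So the conclusion of Theorem \ref{thm:return} for arbitrary
  endomorphisms would imply the dynamical Mordell--Lang conjecture for all endomorphisms of affine varieties.
\end{rmk}

\end{document}
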